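\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=.95in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\HH{\mathbb H}
\def\e{\varepsilon}
\def\jt{\langle t\rangle}
\def\sn{\mathsf s}
\def\cs{\mathsf c}
\def\bU{\mathbf U}
\def\bV{\mathbf V}
\def\bM{\mathbf M}
\def\bE{\mathbf E}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cZ{\mathcal Z}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Kinks with an internal mode can radiate infinitely many breathers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study odd perturbations of a kink with an internal mode, in one dimensional scalar field models whose potential agrees with the sine-Gordon potential near the vacua. The radiation is subject to a non-localized focusing cubic nonlinearity, which is critical for scattering. For all small compactly supported data we prove sharp local decay for all times, including the $t^{-1/2}$ law for the internal mode.

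We then show that the radiation need not disperse. Under an explicit inequality on two constants of the model, an open and dense set of these data produces infinitely many breathers, with distinct speeds and with amplitudes in asymptotically geometric progression. Thus dispersive asymptotic stability, and resolution into finitely many solitons, fail for generic small data.

The constants of the $\phi^4$ model satisfy the inequality, and the theorem applies to potentials that differ from the $\phi^4$ potential only in arbitrarily small neighborhoods of the vacua. The $\phi^4$ equation itself is not covered.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An excited kink slowly transfers the energy of its internal oscillation to outgoing waves. This paper follows those waves for all times, in a class of models where their self-interaction is long-range and focusing.

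\subsection{The model and motivation}

\subsubsection{The equation}
Let $W$ be smooth, even, and positive on $(-\phi_*,\phi_*)$. Our equation is
\begin{equation}\label{eq}
\partial_t^2\phi-\partial_x^2\phi+W'(\phi)=0,\qquad (t,x)\in\R\times\R .
\end{equation}
Near the vacua we assume:
\begin{itemize}
\item[(H1)] There are $\beta>0$ and $0<s_0<1/\beta$ such that $W(\phi_*+s)=\beta^{-2}(1-\cos\beta s)$ for $|s|\le s_0$.
\end{itemize}
Small waves near a vacuum then solve $\partial_t^2u-\partial_x^2u+u=\frac{\beta^2}{6}u^3+O(u^5)$. Let $K$ be the odd kink, $K''=W'(K)$, $K(\pm\infty)=\pm\phi_*$, and let $L=-\partial_x^2+W''(K)$.

\subsubsection{Motivation}
Germain and Pusateri \cite{GP} proved decay at the rate $t^{-1/2}$ in $L^\infty$, and modified scattering, for quadratic Klein-Gordon equations with a potential and no bound states. Their goal was the full asymptotic stability of kinks, above all in the $\phi^4$ model. For odd perturbations they identified the internal mode as the remaining obstacle.

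The natural scenario has two steps. First, the mode is damped through the Fermi golden rule \cite{Sig,SW}, at the rate $t^{-1/2}$ predicted by Manton and Merabet \cite{MM}. Second, the emitted radiation disperses. Our models share three features with the $\phi^4$ equation: an internal mode, damping at the second harmonic, and a focusing long-range nonlinearity. We establish the first step for all times, and show that the second step can fail.

\subsection{Previous results}

\subsubsection{Local stability}
Kowalczyk, Martel and Mu\~noz \cite{KMM} proved that odd perturbations of the $\phi^4$ kink decay locally in the energy space. Other models with internal modes are treated in \cite{KM,CM}, and moving kinks in \cite{CLY}. These results give time-integrated bounds near the kink, and do not describe the far field.

\subsubsection{Global asymptotics with an internal mode}
Kopylova and Komech \cite{KK} proved scattering when $W$ is quadratic to very high order at the vacua. Chen, Diebou, Kairzhan and Pusateri \cite{CDKP} recently obtained the asymptotics of the mode, and scattering, when the non-localized nonlinearity is quartic. Both settings are short-range. For the $\phi^4$ kink, Delort and Masmoudi \cite{DM} proved dispersive estimates for odd data of size $\e$ up to times $\e^{-4+}$. We know of no global-in-time asymptotics in the literature for a kink with an internal mode and a long-range nonlinearity.

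\subsubsection{Breathers}
The sine-Gordon equation has the breathers
\[
\mathcal B_{\eta,c}(t,x)=4\arctan\frac{\eta\,\sin(\sqrt{1-\eta^2}\,t')}{\sqrt{1-\eta^2}\,\cosh(\eta x')},
\qquad (t',x')=\frac{(t-cx,\ x-ct)}{\sqrt{1-c^2}},
\]
for $0<\eta<1$, $|c|<1$; see \cite{AKNS,FT}. Small data with a fixed support contain none. In integrable equations, special large Schwartz data can have infinitely many eigenvalues \cite{Zhou}. In the $\phi^4$ model, small breathers are expected to radiate at an exponentially small rate \cite{SK}.

\subsection{Main result}
We make the usual spectral assumption.
\begin{itemize}
\item[(H2)] On odd functions $L$ has exactly one eigenvalue $\lambda^2$, and $\frac12<\lambda<1$. There is no bounded odd solution $f\neq0$ of $Lf=f$.
\end{itemize}
Let $Y$ be a real eigenfunction with $\int_0^\infty Y^2=1$, and set $k_*=\sqrt{4\lambda^2-1}$, $c_*=k_*/(2\lambda)$. Let $Q,Q_0$ be the odd solutions of
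\begin{equation}\label{Q}
(L-4\lambda^2)Q=-\tfrac12W'''(K)Y^2,\qquad LQ_0=-W'''(K)Y^2,
\end{equation}
such that $Q-Be^{ik_*x}\to0$ and $Q_0\to0$ as $x\to+\infty$, for some $B\in\C$. The Fermi golden rule is
\begin{itemize}
\item[(H3)] $B\ne0$.
\end{itemize}
Define
\begin{equation}\label{gamma}
\gamma=\int_0^\infty\Big[W'''(K)Y^2(Q+Q_0)+\tfrac12W''''(K)Y^4\Big]dx .
\end{equation}
Green's formula gives $\Im\gamma=-2k_*|B|^2$. We set
\begin{equation}\label{constants}
\Gamma=\frac{2k_*|B|^2}{\lambda},\quad b=\frac{\Re\gamma}{\Im\gamma},\quad A=\frac{\beta\lambda}{4|B|},\quad
\Omega=\sqrt{A^2+\frac{b^2}4},\quad \Omega_\pm=\Omega\pm\frac{|b|}2 .
\end{equation}
The condition for the production of breathers is
\begin{itemize}
\item[(H4)] $b\neq0$ and $\Omega_+\big(1-e^{-2\pi\Omega_+}\big)<\Omega_-\big(e^{2\pi\Omega_-}-1\big)$.
\end{itemize}

Fix any $X$ with $K(X)>\phi_*-s_0/2$. Let $\mathcal O_\e$ be the set of odd pairs $(u_0,u_1)$ of functions in $C_c^\infty((-X,X))$ with $\|(u_0,u_1)\|_{H^1\times L^2}<\e$. We give it the topology of $H^1\times L^2$.

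\begin{thm}\label{main}
Assume {\rm(H1)--(H3)} and let $\e$ be sufficiently small. For $(u_0,u_1)\in\mathcal O_\e$, let $\phi$ be the global solution of \eqref{eq} with data $(K+u_0,u_1)$.
\begin{itemize}
\item[(i)] {\rm(Local decay)} There is a complex function $z$, with $|z(t)|\lesssim\e(1+\e^2t)^{-1/2}$, such that for all $t\ge0$
\[
\sup_{|x|\le X}\big|\phi-K-2\Re(zY+z^2Q)-|z|^2Q_0\big|\lesssim|z|^3+\e\jt^{-3/2}.
\]
\item[(ii)] {\rm(The internal mode)} There is a closed, nowhere dense set $\mathcal E\subset\mathcal O_\e$, contained in a Lipschitz graph of codimension two, with the following property. For data in $\mathcal E$ we have $|z|\le\e(1+t)^{-3/2}$. For all other data there are $T\gtrsim\e^{-2}$ and $\theta\in\R$ such that
\begin{equation}\label{zlaw}
z(t)^2=\Gamma^{-1}e^{i\theta-2i\lambda t}(t+T)^{-1+ib}+O\big(\e^{1/2}\jt^{-5/4}\big).
\end{equation}
\item[(iii)] {\rm(Infinitely many breathers)} Assume also {\rm(H4)}, and let the data lie outside $\mathcal E$. There are $\eta_n\in(0,1)$ and distinct $c_n\in(0,1)$, $n\geq1$, with
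\[
\eta_n\sim\eta_\sharp\,e^{-\pi n/\Omega},\qquad c_n-c_*\sim c_\sharp\,e^{-\pi n/\Omega}\qquad(\eta_\sharp>0,\ c_\sharp\ne0),
\]
such that the following holds for each $n$. Every sequence $t_j\to\infty$ has a subsequence along which
\[
\beta\big(\phi(t+t_j,\,x+c_nt_j)-\phi_*\big)
\]
converges, locally uniformly in $(t,x)\in\R^2$, to a space-time translate of $\mathcal B_{\eta_n,c_n}$.
\end{itemize}
\end{thm}

We comment on the conclusions and the assumptions.
\begin{enumerate}
\item \emph{No dispersion.} A moving breather never vanishes identically. So in case (iii),
\[
\liminf_{t\to\infty}\|\phi(t)-K\|_{L^\infty(\R)}>0 .
\]
Moreover $\phi$ is not, asymptotically, the sum of finitely many localized waves and a remainder which tends to zero uniformly.

\item \emph{The condition {\rm(H4)}.} It holds if $b\ne0$ is fixed and $A$ is large, or if $A$ is fixed and $b\neq0$ is small. It is sharp for our mechanism: under the reverse strict inequality, the proof of Proposition \ref{zeros} shows that no eigenvalues accumulate at the emission frequency.

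\item \emph{The role of {\rm(H1)}, and what is not proved.} Equation \eqref{eq} is not assumed to be integrable, and $s_0$ may be arbitrarily small. But we use in an essential way that the far field solves the sine-Gordon equation exactly. We obtain no all-time statement for the unmodified $\phi^4$ equation, where the breathers should themselves decay very slowly. We also do not treat perturbations without symmetry.
\end{enumerate}

\subsection{Applications}

\subsubsection{Potentials close to $\phi^4$}
Let $W_0=\frac12(1-\phi^2)^2$. Its vacua have mass $2$, which a rescaling of $(t,x)$ turns into $1$ without changing $A$ or $b$. A small wave of amplitude $a$ has its squared frequency shifted by $-6a^2$. The sine-Gordon potential with the same mass and the same shift has $\beta^2=12$. In Appendix \ref{app} we find
\begin{equation}\label{phi4}
A^2=\frac{\sinh^2(\sqrt2\,\pi)}{6\pi^2}\approx30.5,\qquad 15<b<22,
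\end{equation}
and deduce the following.

\begin{cor}\label{corphi4}
For small $\delta>0$ there is a smooth even potential $W_\delta$, equal to $W_0$ where $||\phi|-1|\ge2\delta$, with $\|W_\delta-W_0\|_{C^2}\lesssim\delta$, and with the same mass and nonlinear frequency shift at the vacua, to which all of Theorem \ref{main} applies after rescaling.
\end{cor}

\subsubsection{Klein-Gordon equations with a potential}
Consider odd solutions of
\[
\partial_t^2u+(-\partial_x^2+V(x)+1)u=a_2(x)u^2+a_3(x)u^3+(u-\sin u),
\]
where $V,a_2,a_3\in C_c^\infty((-X,X))$, $a_2$ is odd, and $V,a_3$ are even. Our proof applies unchanged, with $K=\phi_*=0$, $\beta=1$, and with $1+V$, $-2a_2$, $-1-6a_3$ in place of $W''(K)$, $W'''(K)$, $W''''(K)$. The coefficient $a_3$ shifts $\Re\gamma$ and leaves $B$ fixed. Hence, whenever (H2) and (H3) hold, (H4) holds for an open set of $a_3$. In particular, the absence of bound states in the theorem of \cite{GP}, which allows such higher order terms, cannot be replaced by a Fermi golden rule.

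\section{Ideas of the proof}

\subsection{An exact boundary condition}
Dispersive estimates cannot control the far field, since it does not decay. Instead we replace the region $x>X$ by a boundary condition at $x=X$. The Weyl function $m(t,h)$ of the sine-Gordon Lax pair solves a Riccati equation in $t$, driven by the boundary values of $\phi$. Its derivative at $h=0$ gives back $(\partial_t+\partial_x)\phi$. This is a form of the global relation of Fokas \cite{Fok}.

We solve the Riccati equation on a circle in the $h$ plane which avoids all the frequencies of the mode. On this circle the equation is damped, except at the two thresholds. This yields a memory kernel of size $t^{-3/2}$, regardless of what the outgoing wave does. The slowly decaying terms are removed with a refined profile, as in \cite{CM}.

\subsection{A scale invariant spectral problem}
By \eqref{zlaw} the outgoing wave has amplitude $(t+T)^{-1+ib}$. Near the emission frequency, the time part of the Lax pair is therefore an integrable perturbation of a Zakharov-Shabat system with potential $As^{-1+ib}$. The coupling $A$ does not depend on $\e$. Scale invariance produces eigenvalues in geometric progression, as in the Efimov effect \cite{Efi}. Condition (H4) says that they lie in the physical half-plane.

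\subsection{From eigenvalues to breathers}
Each eigenfunction stays localized along a ray. We show that the local limits of the solution along this ray are reflectionless, and contain only that eigenvalue. The strategy recalls Remling's theorem \cite{Rem}, and uses the sign of the phase as in \cite{DZ}. The main tool is the maximum principle, so little regularity of the scattering data is needed.

\subsection{Notation and structure of the paper}
Replacing $\phi$ by $\beta\phi$, we assume from now on that $\beta=1$. We write $\HH=\{\Re h>0\}$, $v_p=(\partial_t+\partial_x)v$, and
\[
\sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
The standard basis of $\C^2$ is $e_1,e_2$. Constants may depend on $W$ and $X$. Sections \ref{secspec} and \ref{secprof} are preparatory. Parts (i) and (ii) of Theorem \ref{main} are proved in Sections \ref{secboot} and \ref{secmode}, and part (iii) in Sections \ref{seceig} and \ref{secbr}.

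\section{Spectral theory and the boundary condition}\label{secspec}

\subsection{The Lax pair}
Since $L\ge\lambda^2$ on odd functions, conservation of energy gives a global smooth solution with
\begin{equation}\label{orb}
\sup_t\|(\phi-K,\partial_t\phi)(t)\|_{H^1\times L^2}\lesssim\e .
\end{equation}
Hence $v=\phi-\phi_*$ solves $v_{tt}-v_{xx}+\sin v=0$ for $t\ge0$, $x\ge X$. It equals $v_0=K-\phi_*$ for $x\ge X+t$. The sine-Gordon equation is the compatibility condition $\partial_t\bU-\partial_x\bV+[\bU,\bV]=0$ of the system \cite{AKNS}
\begin{equation}\label{lax}
\partial_x\psi=\bU\psi,\quad \partial_t\psi=\bV\psi,\qquad
\bU=\tfrac14\big(h^{-1}\sigma_3+v_pJ+hN\big),\quad
\bV=\tfrac14\big(h^{-1}\sigma_3+v_pJ-hN\big),
\end{equation}
where $N=\sigma_3\cos v+\sigma_1\sin v$ and $h\in\C\setminus\{0\}$. Both matrices are traceless. They are anti-Hermitian for $h\in i\R$. Set
\[
k=\tfrac i2(h^{-1}+h),\qquad \omega=\tfrac i2(h^{-1}-h),\qquad \Theta=kx+\omega t .
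\]
Then $\omega^2=1+k^2$, $h=i(\omega-k)$, $d\omega=-k\,dh/h$, and
\begin{equation}\label{Im}
\Im k=\frac{\Re h}2\big(|h|^{-2}+1\big),\qquad
\Im\Theta=(x-c(h)t)\Im k,\qquad c(h)=\frac{|h|^2-1}{|h|^2+1}.
\end{equation}

Let $\sn=-\sin(v_0/2)$ and $\cs=\cos(v_0/2)>0$, so that $v_0'=2\sn$. For $v=v_0$, the vector $(\sn h,1+\cs h)e^{i\Theta/2}$ solves \eqref{lax}. From now on $\psi$ is the solution of \eqref{lax} in $\{t\ge0,\ x\ge X\}$ which equals this vector for $x\ge X+t$.

For $\Re h\ge0$ the Hermitian part of $\bU$ has norm at most $\frac12\Im k$. Hence every solution $\xi$ of the $x$ equation satisfies the first of the bounds
\begin{equation}\label{xbound}
|\xi(t,x)|\le e^{|x-x'|\Im k/2}|\xi(t,x')|,\qquad |\psi(t,x)|\le(1+|h|)e^{-\Im\Theta/2}.
\end{equation}
The second follows by letting $x'\to\infty$.

\begin{lem}\label{tbc}
The function $\widehat\psi(t,h)=(e^{-i\Theta/2}\psi)(t,X;h)$ is entire in $h$, and $\widehat\psi(t,0)=e_2$. The Weyl function $m=\psi_1/\psi_2$ satisfies, at $x=X$,
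\begin{equation}\label{tbceq}
m=\tfrac12v_p\,h+O(h^2)\qquad\text{as }h\to0 .
\end{equation}
\end{lem}

\begin{proof}
Only $h=0$ needs attention. For $\Re h\ge0$, $\widehat\psi$ is bounded near $0$ by \eqref{xbound}. For $\Re h\le0$ the Hermitian part of $\bV$ has norm at most $-\frac12\Im\omega+\frac12|\Re h|$, so $|\widehat\psi(t)|\le e^{t|h|/2}|\widehat\psi(0)|$. The singularity is therefore removable. Now expand
\[
\partial_t\widehat\psi=\big[\tfrac1{4h}(\sigma_3+1)+\tfrac14v_pJ+O(h)\big]\widehat\psi
\]
in powers of $h$. At $h=0$ we get successively $\widehat\psi_1=0$, $\partial_t\widehat\psi_2=0$, and $\partial_h\widehat\psi_1=\frac12v_p$.
\end{proof}

The Weyl function solves two Riccati equations, $\partial_xm=\mathcal U(m)$ and
\begin{equation}\label{ric}
\partial_tm=\mathcal V(m):=\tfrac12(h^{-1}-h\cos v)m-\tfrac14(v_p+h\sin v)-\tfrac14(v_p-h\sin v)m^2 .
\end{equation}
Here $\mathcal U$ is obtained from $\mathcal V$ by changing the signs of $\cos v$ and $\sin v$. The static solution is $m_0=\sn h/(1+\cs h)$. Writing $v=v_0+r$ and $m=m_0+(1+m_0^2)\mu$, a computation shows that \eqref{ric} linearizes to
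\begin{equation}\label{linric}
\partial_t\mu=-i\omega\mu+\ell\,r-\tfrac14r_p,\qquad
4\ell=-h+\frac{2\sn^2h}{1+2\cs h+h^2}=\frac{\partial_x\mathfrak f}{\mathfrak f}-i\omega .
\end{equation}
Here $\mathfrak f=(\cs-ik)e^{ikx}$, which solves $L\mathfrak f=\omega^2\mathfrak f$ for $x\ge X$. From now on $\ell$ is evaluated at $x=X$.

\subsection{The contour}
Let $\cD=\{|h-1|<\sqrt2\}$ and $\cC=\partial\cD$. The map $h\mapsto-1/h$ preserves $\omega$, exchanges $\cD$ with its exterior, and reverses the orientation of $\cC$. Its fixed points are $\pm i$, where $k=0$. Thus $\omega$ is injective on $\cD$. On $\cC$ we have $|h|^2=1+2\Re h$, and so, for some $c_0>0$,
\begin{equation}\label{damp}
\Im\omega=-(\Re h)^2/|h|^2\le-c_0|k|^2 .
\end{equation}
The only real values of $\omega$ on $\cC$ are $\pm1$. Every other real value is taken at one point of $\cD$. At that point $k=i\sqrt{1-\omega^2}$ if $|\omega|<1$, while $k$ is real and has the sign of $\omega$ if $|\omega|>1$. Let $h_0\in\cD$ be the point where $\omega=\lambda$. The functions $m_0$, $(1+m_0^2)^{-1}$ and $\ell$ are holomorphic near $\overline\cD$.

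If $f$ is holomorphic near $\overline\cD$ and $f(0)=0$, the residue theorem gives
\begin{equation}\label{cauchy}
\oint_\cC f\,d\omega=\pi f'(0),\qquad \oint_\cC\frac{f\,d\omega}{\omega-\omega(h')}=2\pi i f(h')\quad(0\neq h'\in\cD).
\end{equation}
For a smooth function $f$ on $\cC$, put $f^\dagger(h)=f(-1/h)$ and
\[
|f|_h=|f(h)|+|f^\dagger(h)|+\frac{|f(h)-f^\dagger(h)|}{|k(h)|},\qquad \|f\|=\sup_{h\in\cC}|f|_h .
\]
Then $|fg|_h\le|f|_h|g|_h$ and $|e^{-i\omega t}f|_h\le e^{-c_0|k|^2t}|f|_h$ for $t\geq0$. Since $\oint f\,d\omega=\frac12\oint(f-f^\dagger)\,d\omega$, we have
\begin{equation}\label{gain}
\Big|\oint_\cC f\,d\omega\Big|\lesssim\int_\cC|f|_h|k|^2|dh|,\qquad\text{while}\qquad
\int_\cC e^{-c_0|k|^2t}|k|^2|dh|\lesssim\jt^{-3/2}.
\end{equation}
In particular, both kernels
\[
\mathcal J(t)=\frac2\pi\oint_\cC e^{-i\omega t}\ell\,d\omega,\qquad
\mathcal J_0(t)=\frac1{2\pi i}\oint_\cC\frac{e^{-i\omega t}\ell\,d\omega}{\omega-\lambda}
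\]
are $O(\jt^{-3/2})$. They satisfy $\mathcal J_0(0)=\ell(h_0)$ and $\mathcal J_0'+i\lambda\mathcal J_0=-\frac14\mathcal J$.

\subsection{Linear estimates}
Consider on $[0,X]$ the system
\begin{equation}\label{linsys}
\partial_tr_1=r_2+f_1,\qquad\partial_tr_2=-Lr_1+f_2,\qquad r_1(t,0)=0 .
\end{equation}
Write $r_X(t)=r_1(t,X)$ and $r_p(t)=(r_2+\partial_xr_1)(t,X)$. For $n\in\C$ define
\[
\Lambda(r_1,r_2,n)=\int_0^X(r_2-i\lambda r_1)Y\,dx+Y(X)\big(r_1(X)+4n\big).
\]
By \eqref{linric}, $4\ell(h_0)=Y'(X)/Y(X)-i\lambda$. An integration by parts then shows that
\begin{equation}\label{Lam}
\dot n+i\lambda n=\ell(h_0)r_X-\tfrac14r_p+g\quad\Longrightarrow\quad
(\partial_t+i\lambda)\Lambda(r_1,r_2,n)=\Lambda(f_1,f_2,g).
\end{equation}

\begin{lem}\label{linear}
Suppose that \eqref{linsys} holds on a time interval $[0,T_1]$, with $r_p=\mathcal J*r_X+R$. Let $\Lambda_0=\Lambda(r_1,r_2,\mathcal J_0*r_X)$. Then
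\[
\|r_1(t)\|_{L^\infty}\lesssim|\Lambda_0(t)|+\frac{\|r_1(0)\|_{L^\infty}+\|r_2(0)\|_{L^1}}{\jt^{3/2}}
+\int_0^t\frac{\|(f_1,f_2)(s)\|_{L^\infty}+|R(s)|}{\langle t-s\rangle^{3/2}}\,ds .
\]
\end{lem}

\begin{proof}
Extend $r_1,r_2$ to compactly supported functions of $t\ge0$, and define $f_1,f_2,R$ by the equations. Take Laplace transforms, $\widetilde f=\int_0^\infty e^{i\omega t}f\,dt$ with $\Im\omega>0$, and put $g_j=r_j(0)+\widetilde f_j$. By \eqref{cauchy}, $\widetilde{\mathcal J}=4\ell$. Extend $\widetilde r_1$ continuously to $x>X$ by a multiple of $\mathfrak f$. Using \eqref{linric}, we obtain on the half-line
\[
(L-\omega^2)\widetilde r_1=\mathbf 1_{[0,X]}(g_2-i\omega g_1)+\big(g_1(X)+\widetilde R\big)\delta_X .
\]
Thus $r_1$ is given by Duhamel's formula for the Dirichlet propagator $G_t=\sin(t\sqrt L)/\sqrt L$. In that formula $\partial_tG$ acts on $r_1(0)$ and $f_1$, and $G$ acts on the other terms. The component along $Y$ is $\Re(i\Lambda_0/\lambda)Y$, by \eqref{Lam} with $g=R/4$.

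It remains to check that the continuous part $G^c_t$ has a kernel of size $O(\jt^{-3/2})$ on $[0,X]^2$, and that $\partial_tG_t^c$ has norm $O(\jt^{-3/2})$ on $L^\infty(0,X)$. For $t\le2X+1$ this follows from d'Alembert's formula. For larger $t$, use
\[
G^c_t(x,y)=\frac2\pi\int_0^\infty\frac{\sin t\langle k\rangle}{\langle k\rangle}\,\frac{k^2\varphi(x,k)\varphi(y,k)}{|f_+(0,k)|^2}\,dk .
\]
Here $\varphi$ is the solution of $L\varphi=(1+k^2)\varphi$ with Cauchy data $(0,1)$, and $f_+$ is the Jost solution. By (H2), $f_+(0,0)\neq0$. So the amplitude is smooth, even in $k$, and vanishes at $k=0$. For large $k$ it is a sum of symbols times $e^{ik(\pm x\pm y)}$. Stationary phase gives both bounds.
\end{proof}

\section{The refined profile and its Weyl function}\label{secprof}

Set
\[
F(z)=-i\lambda z-\frac{i\gamma}{2\lambda}|z|^2z=-i\lambda z-\frac\Gamma2(1-ib)|z|^2z,\qquad \cZ=F\partial_z+\overline F\partial_{\bar z}.
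\]
We write $f\equiv g$ if $f-g=O(|z|^4)$, and $f_{jl}$ for the coefficient of $z^j\bar z^l$ in $f$.

Define a real cubic polynomial $\Phi(z;x)$, odd in $x$, by $\Phi_{00}=K$, $\Phi_{10}=Y$, $\Phi_{20}=Q$, $\Phi_{11}=Q_0$, and
\begin{align*}
(L-9\lambda^2)\Phi_{30}&=-W'''(K)YQ-\tfrac16W''''(K)Y^3,\\
(L-\lambda^2)\Phi_{21}&=\gamma Y-W'''(K)Y(Q+Q_0)-\tfrac12W''''(K)Y^3 .
\end{align*}
We take $\Phi_{30}$ outgoing and $\Phi_{21}$ decaying. The latter is possible by \eqref{gamma}. Then
\[
\cZ^2\Phi-\partial_x^2\Phi+W'(\Phi)\equiv0 .
\]
Let $h_{jl}\in\cD$ be the point where $\omega=(j-l)\lambda$. The $\Phi_{jl}$ are bounded with their derivatives, $\Phi_{10}$ and $\Phi_{11}$ decay, and for $j+l\ge1$
\begin{equation}\label{outgoing}
\big(\partial_x-ik(h_{jl})\big)\Phi_{jl}\to0\qquad\text{as }x\to\infty .
\end{equation}

Let $\dot\Phi$ be the part of $\cZ\Phi$ of degree at most three. For $x\ge X$, a superscript $a$ on $\bU,\bV,\mathcal U,\mathcal V$ means that $(v,v_p)$ is replaced by $(\Phi-\phi_*,\dot\Phi+\partial_x\Phi)$. Since $\cZ$ is a derivation,
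\begin{equation}\label{flat}
\cZ\bU^a-\partial_x\bV^a+[\bU^a,\bV^a]\equiv0 .
\end{equation}

\begin{lem}\label{weyl}
For $x\geq X$ there is a cubic polynomial $m^a(z;x,h)$, with $m^a_{00}=m_0$, such that $\cZ m^a\equiv\mathcal V^a(m^a)$. Moreover:
\begin{itemize}
\item[(a)] $m^a=\frac12(\dot\Phi+\partial_x\Phi)h+O(h^2)$ as $h\to0$;
\item[(b)] the coefficients of $m^a$ are holomorphic near $\overline\cD$;
\item[(c)] the coefficient of $|z|^2$ in $\partial_m\mathcal V^a(m^a)$ is zero.
\end{itemize}
\end{lem}

\begin{proof}
By \eqref{linric}, the coefficients are determined recursively by equations
\begin{equation}\label{rec}
i\big(\omega-(j-l)\lambda\big)m^a_{jl}=S_{jl},
\end{equation}
where $S_{jl}$ involves $\Phi$ and the coefficients of lower degree. They are rational in $h$ and vanish at $h=0$. Evaluating \eqref{ric} at $h=0$ gives (a).

By \eqref{flat}, the defect $D=\partial_xm^a-\mathcal U^a(m^a)$ satisfies $\cZ D\equiv\partial_m\mathcal V^a(m^a)D$. Also $D_{00}=0$. Induction on the degree gives $D\equiv0$.

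We prove (b) by induction on the degree, together with boundedness of the coefficients as $x\to\infty$, and decay of those of degree one. Once (b) is known in a given degree, these bounds follow from \eqref{rec} on $\cC$ and the maximum principle. By \eqref{rec}, $m^a_{jl}$ has at most a simple pole, at $h_{jl}$. Since $D\equiv0$, its residue $\varrho(x)$ solves
\[
\varrho'=\partial_m\mathcal U^a(m_0)|_{z=0}\,\varrho=\big(-ik(h_{jl})+O(e^{-x})\big)\varrho .
\]
As $\Im k(h_{jl})\ge0$, either $\varrho=0$ or $|\varrho|$ is bounded below. On the other hand,
\[
S_{jl}=-\tfrac14\big(\partial_x-i(j-l)\lambda+h\big)\Phi_{jl}+o(1)\qquad\text{as }x\to\infty .
\]
Indeed $j+l\le3$, so each remaining term contains a coefficient of degree one or a decaying static factor. At $h_{jl}$ we have $h-i(j-l)\lambda=-ik$. Hence \eqref{outgoing} gives $\varrho\to0$, and so $\varrho=0$.

For (c), differentiate the compatibility condition of the two Riccati equations with respect to $m$. This gives $\partial_x[\partial_m\mathcal V^a(m^a)]\equiv\cZ[\partial_m\mathcal U^a(m^a)]$. A function of the form $\cZ f$ has no $|z|^2$ term. So the coefficient in question is independent of $x$. It tends to zero as $x\to\infty$, because $\Phi_{10}$, $\Phi_{11}$ and, by \eqref{rec}, $m^a_{10},m^a_{01},m^a_{11}$ all do.
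\end{proof}

\section{Bootstrap and local decay}\label{secboot}

Given $z$, we set, on $[0,X]$ and at $x=X$ respectively,
\[
r_1=\phi-\Phi(z),\qquad r_2=\partial_t\phi-\dot\Phi(z),\qquad \mu=\frac{m-m^a(z)}{1+m_0^2}.
\]
We choose $z=z(t)$ so that
\begin{equation}\label{orth}
\Lambda\big(r_1,r_2,\mu(h_0)\big)=0 .
\end{equation}
To see that this is possible, let $\mu^a=(m^a-m_0)/(1+m_0^2)$. From \eqref{linric},
\[
\mu^a_{10}=Y(X)\frac{\ell(h)-\ell(h_0)}{i(\omega-\lambda)},\qquad 4\mu^a_{01}(h_0)=-Y(X).
\]
The Wronskian identity $\partial_\omega(\partial_x\mathfrak f/\mathfrak f)(X)=2\omega\,\mathfrak f(X)^{-2}\int_X^\infty\mathfrak f^2$ then gives
\begin{equation}\label{Lama}
\Lambda\big(\Phi-K,\dot\Phi,\mu^a(h_0)\big)=-2i\lambda z+O(|z|^2).
\end{equation}
So \eqref{orth} determines a smooth small $z(t)$ as long as $(m-m_0)(h_0)$ is small. Define
\[
\rho(t)=\|r_1(t)\|_{L^\infty(0,X)}+|r_p(t)|+|\mu(t,h_0)|,\qquad e=\dot z-F(z).
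\]

\begin{prop}\label{boot}
For all $t\ge0$, $\widehat\psi_2$ has no zero in $\overline\cD$, and
\begin{equation}\label{bootconc}
\rho\lesssim\e\jt^{-3/2},\qquad |z|\lesssim\e(1+\e^2t)^{-1/2},\qquad |e|\lesssim|z|\rho+\rho^2+|z|^4 .
\end{equation}
Moreover $\int_0^\infty|r_2(t,X)|\,dt\lesssim\e$.
\end{prop}

This proves Theorem \ref{main}(i).

\begin{proof}
At $t=0$ the quantities $|z|$, $\|\mu\|$, $\rho$ and $\|r_2\|_{L^1}$ are $O(\e)$. Suppose that on $[0,T_1]$ the function $\widehat\psi_2$ has no zero in $\overline\cD$, and that
\begin{equation}\label{boothyp}
|z|+\|\mu\|\le\e^{1/2},\qquad\rho\le\bar\rho:=C_0\e\jt^{-3/2}.
\end{equation}
Below, constants are independent of $C_0$, and $\e$ is small in terms of $C_0$.

The pair $(r_1,r_2)$ solves \eqref{linsys}. Subtracting the equation of $m^a$ from \eqref{ric} gives
\begin{equation}\label{mueq}
\partial_t\mu=(-i\omega+g_1)\mu+g_2\mu^2+G,\qquad G=\ell\,r_X-\tfrac14r_p+g_0 .
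\end{equation}
The $g_j$ are holomorphic near $\overline\cD$. Uniformly there, and on $[0,X]$,
\begin{equation}\label{sources}
|f_1|+|\partial_xf_1|+|f_2|+|g_0|\lesssim|z|\rho+\rho^2+|z|^4+|e|,\qquad g_j=g_j^a(z)+O(|z|^3+\rho)\quad(j=1,2).
\end{equation}
Here $g_1^a,g_2^a$ are quadratic polynomials. By Lemma \ref{weyl}(c), $g_1^a$ contains only the monomials $z,\bar z,z^2,\bar z^2$.

\smallskip
\emph{Step 1: the mode.} Differentiate \eqref{orth}, using \eqref{Lam} and \eqref{mueq} at $h_0$. By \eqref{Lama}, the terms containing $e$ add up to $2i\lambda e+O(|z||e|)$. This gives the bound on $e$ in \eqref{bootconc}, and hence
\[
\tfrac d{dt}|z|\le-\tfrac\Gamma4|z|^3+C\bar\rho|z|+C\bar\rho^2 .
\]
For large $C_1$, the function $C_1\e(1+\e^2t)^{-1/2}\exp\big(C(1+C_0)\int_0^t\bar\rho\big)$ is a supersolution. This gives the bound on $z$. In particular,
\begin{equation}\label{zpowers}
\int_0^{T_1}|z|^3dt\lesssim\e,\qquad |z|^3\lesssim\e^{1/2}\jt^{-5/4},\qquad|z|^4\lesssim\e\jt^{-3/2}.
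\end{equation}

\smallskip
\emph{Step 2: the Riccati equation on $\cC$.} The divisors $\omega+j\lambda$, $|j|\le2$, do not vanish on $\cC$. So there is a quadratic polynomial $p(z)$, with coefficients holomorphic near $\cC$, such that
\[
\cZ p+(-i\omega+g_1^a)p-g_2^a=O(|z|^3).
\]
The function $\nu=\mu/(1+p\mu)$ satisfies
\[
\partial_t\nu=(-i\omega+g_1)\nu+\big[g_2-\partial_tp+(i\omega-g_1)p\big]\nu^2+(1-p\nu)^2G
=(-i\omega+g_1^a+q)\nu+G,
\]
where $\|q\|\lesssim|z|^3+\rho$. Let $E(t,s)=\exp\int_s^t(g_1^a+q)$. Each monomial of $g_1^a$ is a multiple of its own time derivative, up to $O(|z|^3+|e|)$. Hence $\|E(t,s)-1\|\lesssim C_0\e$, and
\begin{equation}\label{nu}
\nu(t)=e^{-i\omega t}E(t,0)\nu(0)+\int_0^te^{-i\omega(t-s)}E(t,s)G(s)\,ds .
\end{equation}
Therefore $\|\mu\|\lesssim C_0\e$. Split
\[
\mu=\mu_L+\mu_N,\qquad \mu_L=\int_0^te^{-i\omega(t-s)}\big(\ell\,r_X-\tfrac14r_p\big)(s)\,ds .
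\]
By \eqref{nu} and the identity $\mu-\nu=p\mu\nu$,
\begin{equation}\label{muN}
|\mu_N(t)|_h\lesssim\e e^{-c_0|k|^2t}+\int_0^te^{-c_0|k|^2(t-s)}\big(\e^{1/2}\rho+|z|^4\big)(s)\,ds .
\end{equation}
The last bracket is $O(\e\langle s\rangle^{-3/2})$.

\smallskip
\emph{Step 3: closing the estimates.} By \eqref{tbceq} and Lemma \ref{weyl}, $\mu$ is holomorphic near $\overline\cD$, with $\mu(0)=0$ and $2\partial_h\mu(0)=r_p$. Apply \eqref{cauchy} to $\mu$. The term containing $r_p$ in $\mu_L$ is invariant under $h\mapsto-1/h$, so it integrates to zero. We get
\[
r_p=\mathcal J*r_X+R,\qquad\mu(h_0)=\mathcal J_0*r_X+R_0,
\]
where $R$ and $R_0$ are the contributions of $\mu_N$. By \eqref{gain} and \eqref{muN}, both are $O(\e\jt^{-3/2})$. Condition \eqref{orth} now reads $\Lambda_0=-4Y(X)R_0$. Lemma \ref{linear} and \eqref{sources} give $\|r_1\|_{L^\infty}\lesssim\e\jt^{-3/2}$, and then $\rho\lesssim\e\jt^{-3/2}$.

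For large $C_0$ this improves \eqref{boothyp}. By the maximum principle $m$ stays bounded in $\overline\cD$. Since $\widehat\psi\ne0$, no zero of $\widehat\psi_2$ can appear. The bootstrap is closed.

Finally, $r_\pm=r_2\pm\partial_xr_1$ satisfy $(\partial_t\mp\partial_x)r_\pm=O(\e\jt^{-3/2})$, with $r_-=-r_+$ at $x=0$ and $r_+=r_p$ at $x=X$. Integration along characteristics gives the bound on $r_2(\cdot,X)$.
\end{proof}

\section{Asymptotics of the internal mode}\label{secmode}

We prove Theorem \ref{main}(ii). Let $\mathcal E$ be the set of data for which $|z(t)|\le\e(1+t)^{-3/2}$ for all $t\geq0$. It is closed, since $z(t)$ depends continuously on the data.

\subsection{Data outside $\mathcal E$}
Let $t_1$ be the infimum of the times at which the inequality fails. At a time of equality, \eqref{bootconc} gives $\frac d{dt}\log|z|\ge-C\e\jt^{-3/2}>-\frac{3}{2(1+t)}$. So $|z|\ge\e(1+t)^{-3/2}$ for all $t\ge t_1$. For these times, \eqref{bootconc} and \eqref{zpowers} give $|e|\lesssim\e^{1/2}\jt^{-5/4}|z|$. Thus $I=|z|^{-2}$ satisfies
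\[
\dot I=\Gamma+q_1I,\qquad\tfrac d{dt}\arg z^2=-2\lambda+b\Gamma/I+q_2,\qquad |q_1|+|q_2|\lesssim\e^{1/2}\jt^{-5/4}.
\]
With $\chi=\exp\int_t^\infty q_1$ we have $(\chi I)'=\Gamma\chi$. Define $T$ by $\Gamma(t_1+T)=(\chi I)(t_1)$. Then
\[
I=\Gamma(t+T)\big(1+O(\e^{1/2}\jt^{-1/4})\big).
\]
Integrating the phase gives \eqref{zlaw} for $t\ge t_1$. Since $I(t_1)\gtrsim\e^{-2}(1+t_1)^3$, we have $T\gtrsim\e^{-2}(1+t_1)^3$. Hence, for $t<t_1$, both $z^2$ and the main term of \eqref{zlaw} are $O(\e^2\jt^{-3})$.

\subsection{The size of $\mathcal E$}
Take two data in $\mathcal E$ at distance $d$, and denote differences by $\delta$. Let $\rho_\delta$ be the quantity $\rho$ computed on the differences, and let $D=\sup_t\jt^{3/2}(|\delta z|+\rho_\delta)<\infty$.

The terms $e,f_1,f_2,g_0$ are smooth functions of $(z,r_1,r_p,\mu(h_0))$ which vanish to second order. So their differences are $O(\e D\jt^{-3})$. Integrating the equation for $\delta z$ from $t=\infty$ gives $|\delta z|\lesssim\e D\jt^{-2}$.

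Next, $\|\delta g_1^a\|+\|\delta q\|\lesssim(D+\e\|\delta\nu\|)\jt^{-3/2}$. So \eqref{nu} gives $\|\delta\nu\|+\|\delta E\|\lesssim d+D$, and then
\[
|\delta\mu_N|_h\lesssim(d+\e D)\Big(e^{-c_0|k|^2t}+\int_0^te^{-c_0|k|^2(t-s)}\langle s\rangle^{-3/2}ds\Big).
\]
Step 3 of the previous proof is linear, and yields $\rho_\delta\lesssim(d+\e D)\jt^{-3/2}$. Hence $D\lesssim d$ and $|\delta z(0)|\lesssim\e d$. By \eqref{Lama},
\[
\Big|\int_0^X(\delta u_1-i\lambda\,\delta u_0)Y\,dx\Big|\lesssim\e d .
\]
Thus $\mathcal E$ lies in a Lipschitz graph over the kernel of this functional, which has real codimension two. In particular $\mathcal E$ has empty interior.

\section{The eigenvalues of the radiation}\label{seceig}

\subsection{Normal form along the boundary}
The outgoing second harmonic corresponds to the point $h_*=i(2\lambda+k_*)$. There $\omega=2\lambda$, $k=-k_*$ and $c(h_*)=c_*$. The matrix
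\[
P_0=(1-h^2)^{-1/2}\begin{pmatrix}1-\cs h&\sn h\\ \sn h&1+\cs h\end{pmatrix}
\]
conjugates the static $\bV$ to $-\frac{i\omega}2\sigma_3$. It has determinant one, and is unitary for $h\in i\R$. We call $h'\neq0$ \emph{non-resonant} if $\omega(h')\notin\{0,\pm\lambda,\pm2\lambda\}$.

\begin{lem}\label{nf}
Let $h'$ be non-resonant or equal to $h_*$. There is a smooth matrix $P(z;h)=P_0+O(|z|)$ of determinant one, holomorphic near $h'$, such that at $x=X$
\[
P^{-1}\bV^aP-P^{-1}\cZ P=-\frac{i\omega}2\sigma_3+\begin{pmatrix}0&\alpha z^2\\-\bar\alpha\bar z^2&0\end{pmatrix}+O(|z|^3).
\]
The constant $\alpha$ is zero in the non-resonant case, and $|\alpha|=k_*|B|/2=\Gamma A$ if $h'=h_*$.
\end{lem}

\begin{proof}
For all $x\ge X$, take $P=P_0e^{P_1}e^{P_2}$, with $P_j$ traceless and homogeneous of degree $j$ in $z,\bar z$. Removing a monomial $z^j\bar z^l$ requires dividing by $(j-l)\lambda$ on the diagonal, and by $(j-l)\lambda\mp\omega$ off the diagonal. So all terms of degree one can be removed, and $P_1$ is anti-Hermitian for $h\in i\R$.

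In degree two there remains a term $\kappa(x,h)|z|^2\sigma_3$. Near $h_*$ the two displayed entries also remain. Their coefficients may be frozen at $h_*$, because $\omega-2\lambda$ has a simple zero there.

Now write \eqref{flat} in the new gauge. In degree zero it shows that the new $\bU^a$ starts with a diagonal matrix $d(x,h)\sigma_3$, with $d(x,h_*)\in i\R$. In degree one it shows that the new $\bU^a$ has no linear term. Its resonant components in degree two are
\[
\partial_x\kappa=0,\qquad\partial_x\alpha=2d(x,h_*)\alpha .
\]
So $\kappa$ and $|\alpha|$ can be computed in the limit $x\to\infty$, where $Y$, $Q_0$ and $v_0$ vanish. This gives $\kappa=0$ and $|\alpha|=\frac14\lim|(\partial_x-2i\lambda+h_*)Q|=k_*|B|/2$.
\end{proof}

If $\xi$ solves the $t$ equation at $x=X$, then $w=P(z(t))^{-1}\xi$ solves the normal form system, with a traceless error
\begin{equation}\label{Ebound}
|\bE(t,h)|\lesssim|z|^3+\rho\lesssim\e^{1/2}\jt^{-5/4},
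\end{equation}
which is holomorphic in $h$. We extend such solutions to $x>X$ by the $x$ equation. Since $\psi^-$ below is small on the boundary, \eqref{xbound} will give
\begin{equation}\label{psiminus}
|\psi^-(t,x)|\lesssim e^{\Im\Theta/2}\qquad(\Re h\ge0,\ |h|>1).
\end{equation}

\begin{cor}\label{nonres}
Near a non-resonant point the following hold.
\begin{itemize}
\item[(a)] Every solution satisfies $|\xi(t,X)|\lesssim e^{t|\Im\omega|/2}|\xi(0,X)|$.
\item[(b)] Where $\Im\omega\le0$, we have $|\widehat\psi(t)-\widehat\psi(0)|\lesssim\e^{1/2}(1+|h|)$. This also holds near $h=\infty$.
\item[(c)] Where $\Im\omega\le0$, there is a solution $\psi^-$ with $|\psi^-(t,X)|\lesssim e^{t\Im\omega/2}$ and $\det(\psi^-,\psi)\neq0$. It is continuous in $h$, and holomorphic where $\Im\omega<0$.
\end{itemize}
\end{cor}

\begin{proof}
We have $\dot w=(-\frac{i\omega}2\sigma_3+\bE)w$ with $\int|\bE|\lesssim\e^{1/2}$. For $\xi=\psi$, the vector $w(0)$ is a multiple of $e_2+O(\e)$. Gronwall's lemma gives (a) and (b). Volterra iteration from $t=\infty$, starting with $e^{-i\omega t/2}e_1$, gives (c).

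Near $h=\infty$, first change gauge by $e^{vJ/2}$. This turns $\bV$ into
\[
\tfrac14\big(-h\sigma_3+(v_x-v_t)J+h^{-1}e^{-vJ/2}\sigma_3e^{vJ/2}\big).
\]
The off-diagonal divisors have size $|h|$. So the construction of Lemma \ref{nf} is uniform as $h\to\infty$, with a gauge whose off-diagonal part is $O(1/h)$. The error now contains $|r_2(t,X)|$ as well, and this is controlled by Proposition \ref{boot}.
\end{proof}

\subsection{Accumulation at $h_*$}
Let $\Delta$ be a small closed disc centered at $h_*$, with radius independent of $\e$. Let $\Delta^+=(\Delta\cap\overline\HH)\setminus\{h_*\}$. We use $\zeta=\omega-2\lambda$ as a coordinate on $\Delta$. On $\Delta^+$ we take $-\pi\le\arg\zeta\le0$.

\begin{prop}\label{zeros}
Assume {\rm(H4)} and \eqref{zlaw}. For $h\in\Delta^+$ there is a solution $\psi^-\neq0$ of \eqref{lax}, continuous in $h$ and holomorphic in the interior, which satisfies \eqref{psiminus} uniformly. Near $h_*$, the zeros of $a=\det(\psi^-,\psi)$ in $\Delta^+$ are simple, and form a sequence $h_n$ with
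\[
\zeta(h_n)\sim\zeta_\sharp e^{-\pi n/\Omega},\qquad\Im\zeta_\sharp<0,\qquad\Re\zeta_\sharp\ne0 .
\]
Moreover $|a|$ is bounded below on a sequence of half-circles $|\zeta|={\rm const}$ shrinking to $h_*$.
\end{prop}

\begin{proof}
\emph{Reduction.} Put $s=t+T$ and insert \eqref{zlaw} in Lemma \ref{nf}. Set $y=e^{i(\lambda t-\frac b2\log s-\theta')\sigma_3}w$, with a suitable real constant $\theta'$. We obtain
\begin{equation}\label{ysys}
\frac{dy}{ds}=\Big(-\frac{i\zeta}2\sigma_3+\frac{\bM}s+\bE\Big)y,\qquad
\bM=\begin{pmatrix}-ib/2&A\\-A&ib/2\end{pmatrix},
\end{equation}
with a new traceless $\bE=O(\e^{1/2}\jt^{-5/4})$. Up to a non-vanishing holomorphic factor, $\psi$ corresponds to a solution with $y(T)=e_2+O(\e)$. The matrix $\bM$ is anti-Hermitian, with eigenvalues $\pm i\Omega$. Hence the propagator of \eqref{ysys} from $s'$ to $s$ is $O(e^{|s-s'||\Im\zeta|/2})$.

\smallskip
\emph{The model.} By the standard theory of singular points, the system $\mathcal Y'(\tau)=(-\frac i2\sigma_3+\bM/\tau)\mathcal Y$ has a solution on $-\pi\le\arg\tau\le0$ such that
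\[
\mathcal Y=\tau^{-ib/2}e^{-i\tau/2}\big(e_1+O(1/\tau)\big)\quad(\tau\to\infty),\qquad
\mathcal Y=\big(1+O(\tau)\big)\tau^{\bM}\mathcal Y_0\quad(\tau\to0).
\]
In particular $|\mathcal Y|\lesssim e^{\Im\tau/2}$. Let $p_\pm$ be the components of $\mathcal Y_0$ in an orthonormal eigenbasis of $\bM$ of determinant one. The norm $|\mathcal Y|$ is constant on each real half-axis. Comparing its values at $0$ and at $\infty$ gives
\[
|p_+|^2+|p_-|^2=1,\qquad e^{2\pi\Omega}|p_+|^2+e^{-2\pi\Omega}|p_-|^2=e^{-\pi b}.
\]
Therefore
\begin{equation}\label{pratio}
\frac{|p_-|^2}{|p_+|^2}=e^{2\pi\Omega}\,\frac{\sinh\pi(\Omega+b/2)}{\sinh\pi(\Omega-b/2)} .
\end{equation}

\smallskip
\emph{The Wronskian.} Volterra iteration from $s=\infty$ gives a solution $y^-=\mathcal Y(\zeta s)+o(e^{s\Im\zeta/2})$ of \eqref{ysys}, with $|y^-|\lesssim e^{s\Im\zeta/2}$ uniformly. It defines $\psi^-$, which we normalize so that $a=\det(y^-,y)$. Then
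\[
a=\lim_{s\to\infty}\det(\mathcal Y(\zeta s),y)=\det\big(\mathcal Y(\zeta T),y(T)\big)+\int_T^\infty\det\big(\mathcal Y(\zeta s),\bE y\big)\,ds .
\]
The integrand is $O(|\bE|)$. By dominated convergence, as $\zeta\to0$ in $\Delta^+$,
\begin{equation}\label{aasym}
a=\det(\zeta^{\bM}\mathcal Y_0,y_\infty)+o(1)=p_+q_-\zeta^{i\Omega}-p_-q_+\zeta^{-i\Omega}+o(1).
\end{equation}
Here $q_\pm$ are the components of
\[
y_\infty=\Big(T^{-\bM}y(T)+\int_T^\infty s^{-\bM}\bE y\,ds\Big)\Big|_{\zeta=0}=T^{-\bM}e_2+O(\e^{1/2}).
\]
Since $\langle\bM e_2,e_2\rangle=ib/2$, we have $|q_\pm|^2=(\Omega\pm b/2)/(2\Omega)+O(\e^{1/2})$.

As a function of $\log\zeta$, the main term of \eqref{aasym} has simple zeros, spaced by $\pi/\Omega$. They lie on the line $\arg\zeta=-\vartheta$, where $e^{4\Omega\vartheta}=|p_-q_+|^2/|p_+q_-|^2$. By \eqref{pratio},
\[
\Big|\vartheta-\frac\pi2\Big|=\frac1{4\Omega}\log\frac{\Omega_+\sinh\pi\Omega_+}{\Omega_-\sinh\pi\Omega_-}+O(\e^{1/2}).
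\]
Condition (H4) says exactly that the first term on the right lies in $(0,\pi/2)$. So for small $\e$ we have $0<\vartheta<\pi$ and $\vartheta\neq\pi/2$. Rouch\'e's theorem in the variable $\log\zeta$ gives the zeros of $a$. The half-circles are taken midway between consecutive zeros.
\end{proof}

Set $\eta_n=\Re h_n/|h_n|$ and $c_n=c(h_n)$. Since $h_n=h_*\big(1+\zeta(h_n)/k_*+O(\zeta(h_n)^2)\big)$, these sequences have the asymptotics stated in Theorem \ref{main}(iii).

We discard finitely many terms and relabel. Then the $c_n$ are distinct, $a(i|h_n|)\ne0$, and $h_n$ is the only zero of $a$ in $\Delta^+$ of modulus $|h_n|$. For the last point, note that the zeros which are away from $h_*$ and have modulus close to $|h_*|$ lie in a compact subset of $\HH$, so there are finitely many.

\section{Convergence to breathers}\label{secbr}

Fix $n$ and a sequence $t_j\to\infty$, and let $x_j=c_nt_j$. In this section constants may depend on the solution and on $n$. By \eqref{orb}, a subsequence of $v(t+t_j,x+x_j)$ converges locally uniformly to a finite energy solution $v^\infty$ of the sine-Gordon equation. Its Cauchy data at $t=0$ are the weak limits in $H^1_{loc}\times L^2_{loc}$. We must show that they are the data of a breather.

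\subsection{The limiting spectral problem}
Let $\bU^\infty(x;h)$ be the matrix $\bU$ for these data. Solutions of the $x$ equation at time $t_j$, recentered at $x_j$ and with convergent values there, converge locally uniformly to solutions of $\xi'=\bU^\infty\xi$.

Since $\bU^\infty+\frac{ik}2\sigma_3\in L^2(\R)$, this equation has an exponential dichotomy on each half-line when $h\in\HH$. So there is one line of solutions which decay at $+\infty$, and one line of solutions which decay at $-\infty$. All other solutions grow at the respective end. The two lines depend holomorphically on $h$, and tend to $\C e_2$ and $\C e_1$ as $h\to0^+$. We call $h$ an \emph{eigenvalue} if they coincide.

Let $\Pi(x;h)$ be the projection onto the first line along the second. It is meromorphic in $\HH$, its poles are the eigenvalues, and $\Pi(x;\bar h)=\overline{\Pi(x;h)}$.

\begin{lem}\label{eig}
The point $h_n$ is an eigenvalue.
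\end{lem}

\begin{proof}
At $h_n$ we have $\psi=b_n\psi^-$ for some $b_n\neq0$. So \eqref{xbound}, \eqref{psiminus} and \eqref{Im} give
\[
|\psi(t,x)|\lesssim e^{-|x-c_nt|\Im k/2}.
\]
Differentiate $a=\det(\psi^-,\psi)$ in $h$, at $x=X$. By Cauchy's estimates $\det(\partial_h\psi^-,\psi)\to0$ as $t\to\infty$. Hence $\det(\psi,\partial_h\psi)(t,X)\to b_na'(h_n)\ne0$.

On the other hand $\det(\psi,\partial_h\psi)$ vanishes at $x=\infty$, and its $x$ derivative is $\det(\psi,(\partial_h\bU)\psi)=O(|\psi|^2)$. Thus $\int_X^\infty|\psi|^2dx$ is bounded below for large $t$. A subsequence of $\psi(t_j,x_j+\cdot)$ therefore converges to a non-zero solution which decays at both ends.
\end{proof}

\begin{lem}\label{compare}
Let $h\in\HH$ not be an eigenvalue. Let $\xi_j,\chi_j$ solve the $x$ equation at time $t_j$, and suppose that
\[
\limsup_{j\to\infty}\frac{|\xi_j||\chi_j|}{|\det(\xi_j,\chi_j)|}(x_j+x)\le C\qquad\text{for every }x\in\R .
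\]
Then the operator norm of $\Pi$ satisfies $|\Pi(x;h)|\le C$ for every $x$.
\end{lem}

\begin{proof}
Normalize so that $|\xi_j(x_j)|=1$ and the determinant is one. In the limit we get independent solutions with $|\xi||\chi|\le C$ on $\R$. At each end one of them must decay, and it cannot be the same one at both ends. Hence $|\Pi|=|\xi||\chi|$.
\end{proof}

\subsection{The limit is reflectionless}

\begin{prop}\label{rational}
For each $x$, $\Pi(x;\cdot)$ extends to a rational function, bounded at $\infty$, with $\Pi(x;-h)=\Pi(x;h)^T$. Its poles are $\pm h_n$ and $\pm\bar h_n$, and they are simple.
\end{prop}

\begin{proof}
By conjugation symmetry it suffices to prove estimates for $\Im h\geq0$.

\smallskip
\emph{Step 1: two bounds.} We claim that
\begin{equation}\label{twobounds}
|\Pi|\lesssim1/|a|\quad\text{in }\Delta\cap\HH,\qquad|\Pi|\lesssim1\quad\text{in }\HH\setminus(\Delta\cup-\Delta).
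\end{equation}
For the first bound, apply Lemma \ref{compare} to $\psi$ and $\psi^-$. For the second, use $\psi$ and the solution equal to $e_1$ at $(t_j,X)$. By \eqref{xbound}, it is enough to show that $|\widehat\psi_2(t_j,h)|\gtrsim1+|h|$ there.

We have $\widehat\psi_2(0,h)=1+\cs h$. On $\cC$, and on $\overline\HH\setminus(\cD\cup\Delta\cup-\Delta)$, all points are non-resonant and $\Im\omega\le0$. By compactness in the Riemann sphere, Corollary \ref{nonres}(b) holds uniformly on these sets. It extends to $\cD$ by the maximum principle. This proves \eqref{twobounds}.

\smallskip
\emph{Step 2: points of a different speed.} Let $h'\in\overline\HH$ be non-resonant, with $|h'|\notin\{1,|h_n|\}$. We claim that $\Pi$ is bounded near $h'$, and that $|\Pi|\to1$ as $h\to h'$ if $h'\in i\R$.

Let $D$ be a small disc centered at $h'$, intersected with $\overline\HH$. If $|h'|>1$, then $\psi^-$ is defined on $D$, by Corollary \ref{nonres}(c) or Proposition \ref{zeros}, and $a=\det(\psi^-,\psi)$ is not identically zero. Its zeros form a countable set in $\HH$ and a null set in $i\R$. So we can choose the radius so that $a\ne0$ on the closed circular part of $\partial D$.

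Put $\xi=\psi$ if $|h'|<|h_n|$, and $\xi=\psi^-$ if $|h'|>|h_n|$. Let $\chi$ be the solution of \eqref{lax} whose value at $(0,X)$ is a fixed unit vector orthogonal to $\xi(0,X;h')$. Fix $x$, and evaluate at $(t_j,x_j+x)$ with $j$ large. By \eqref{Im}, $\Im\Theta\geq0$ on $D$ in the first case, and $\Im\Theta\leq0$ in the second. Therefore
\[
|\xi|\lesssim e^{-|\Im\Theta|/2}\ \text{ on }D,\qquad|\chi|\lesssim e^{|\Im\Theta|/2}\ \text{ on the circular part of }\partial D,
\]
with constants independent of $j$ and $x$. For the bound on $\chi$, expand it in $\psi$ and $\psi^-$ if $|h'|>1$. If $|h'|<1$, use Corollary \ref{nonres}(a) and \eqref{xbound}.

On $D\cap i\R$ the norms $|\xi|$ and $|\chi|$ do not depend on $(t,x)$. The function $\log(|\xi||\chi|)$ is subharmonic in $h$. It is therefore bounded by a fixed harmonic function $H$. The boundary values of $H$ are a constant on the circular part, and $\log(|\xi||\chi|)(0,X;h)$ on $D\cap i\R$. Lemma \ref{compare} gives
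\[
|\Pi(x;h)|\le e^{H(h)}/|\det(\xi,\chi)(h)| .
\]
At $h'$ the denominator equals $(|\xi||\chi|)(0,X;h')>0$. The claim follows.

\smallskip
\emph{Step 3: reflection.} A projection whose norm is close to one is close to being self-adjoint. So $\Pi-\Pi^*\to0$ at all but finitely many points of $i\R$. By Schwarz reflection, $\Pi$ extends across $i\R$ away from these points, with $\Pi(-\bar h)=\Pi(h)^*$.

The exceptional points are $0$, $\infty$, $\pm i$, $\pm1/h_*$, $\pm i|h_n|$ and $\pm h_*$. By \eqref{twobounds}, $\Pi$ is bounded near all of them except possibly $\pm h_*$. By Step 2 it is holomorphic in a punctured neighborhood of $\pm h_*$. By Proposition \ref{zeros} it is bounded on closed curves shrinking to these points. So all these singularities are removable.

By Step 2 and \eqref{twobounds}, a pole in $\HH$ with $\Im h\geq0$ is a zero of $a$ in $\Delta^+$ of modulus $|h_n|$. Hence it is $h_n$, and it is simple. It is present by Lemma \ref{eig}.
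\end{proof}

\subsection{End of the proof of Theorem \ref{main}}
The range of $\Pi(x;h)$ is spanned by a real polynomial vector $p(x;h)$ with coprime entries. We normalize it by $p(x;0)=e_2$. Then
\[
\Pi=\frac{p(h)p(-h)^T}{d(h)},\qquad d(h)=p(-h)^Tp(h).
\]
The numerator never vanishes. So $d$ has exactly the simple zeros $\pm h_n,\pm\bar h_n$, and $d(0)=1$. Thus $d$ is independent of $x$, and $p$ has degree two. Its coefficients are bounded, since $|p|^2=d$ on $i\R$.

The range of $\Pi$ is transported by the $x$ equation, so $\partial_xp-\bU^\infty p=\varsigma p$ for a scalar $\varsigma$. By coprimality, $\varsigma$ has only simple poles, at $0$ and $\infty$. It is odd in $h$, because $\bU^\infty(-h)^T=-\bU^\infty(h)$ and $\partial_xd=0$. The leading terms at $0$ and $\infty$ give $\varsigma=\frac14(h^{-1}\pm h)$. The solution $pe^{-\varsigma x}$ must grow at $-\infty$ for large real $h$, so the sign is $+$. That is, $\varsigma=-ik/2$.

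Hence $p(h)e^{ikx/2}$ and $Jp(-h)e^{-ikx/2}$ solve the $x$ equation, with Wronskian $d(h)$. At $h_n$ they are proportional, with a non-zero factor independent of $x$. This is the linear system for the coefficients of $p$ which defines the reflectionless potentials with eigenvalues $h_n,\bar h_n$. These potentials are the Cauchy data of the space-time translates of $\mathcal B_{\eta_n,c_n}$; see \cite[Part II, Chapter II]{FT}. By uniqueness of finite energy solutions, $v^\infty$ is such a translate. \qed

\appendix
\section{The constants of the $\phi^4$ model}\label{app}

\noindent\emph{Computation of $A$ and $b$.}
For $W_0$ we have $K=\tanh x$, $L=-\partial_x^2+4-6S$ with $S=\operatorname{sech}^2x$, $\lambda^2=3$, $k_*^2=8$, and $Y=\sqrt3\,K\sqrt S$. The generalized eigenfunctions $f_k=(3K^2-1-k^2-3ikK)e^{ikx}$ show that (H2) holds after rescaling.

Let $g=K^3S$. From $L(KS)=6KS^2$ and $L(xS)=4KS$ we get $Q_0=3(2KS-3xS)$. Using $\int_0^\infty K^4S^2=\frac2{35}$ and $\int_0^\infty xK^3S^2=\frac7{90}$, we find
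\[
\frac\gamma9=-\frac{38}{35}-36\big\langle g,(L-12-i0)^{-1}g\big\rangle_{L^2(\R)} .
\]
The formula $\int Se^{ikx}dx=\pi k/\sinh(\pi k/2)$ gives
\[
\Big|\int_\R gf_k\,dx\Big|=\frac{\pi k^2(4+k^2)|k^2-2|}{48\,|\sinh(\pi k/2)|}.
\]
So the spectral measure of $g$ has, at the point $4+E$, the density
\[
w(E)=\frac{\pi E^{3/2}(4+E)(E-2)^2}{4608\,(1+E)\sinh^2(\pi\sqrt E/2)} .
\]
It also has the atom $3\pi^2/512$ at the point $3$, and total mass $4/63$. Hence
\[
\frac{\Im\gamma}9=-\frac{6\sqrt2\,\pi^2}{\sinh^2(\sqrt2\pi)}\approx-0.0464,\qquad
\frac{\Re\gamma}9=-\frac{38}{35}+\frac{3\pi^2}{128}-36\ \mathrm{p.v.}\!\int_0^\infty\frac{w(E)}{E-8}\,dE .
\]
The first formula gives the value of $A$ in \eqref{phi4}. In the second, the first two terms add up to $-0.854\ldots$

Since $\int w<0.0057$, the region $|E-8|\ge2$ contributes at most $0.0029$ to the principal value. On $[6,10]$, each bracket in
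\[
\frac{w'}w=\Big[\frac3{2E}+\frac1{4+E}+\frac2{E-2}\Big]-\Big[\frac1{1+E}+\frac{\pi\coth(\pi\sqrt E/2)}{2\sqrt E}\Big]
\]
is decreasing, and the endpoint values give $|w'/w|\le\frac13$. Thus $w\le e^{2/3}w(8)<8\cdot10^{-4}$ there. This region contributes at most $4\sup|w'|<0.0011$. Therefore $-1<\Re\gamma/9<-0.7$, and $15<b<22$. This agrees with the numerical value $b\approx18.4$ which follows from \cite{BO}.

Since $A^2>1+|b|$ we have $\Omega_->1$. So $\Omega_+=A^2/\Omega_-<31<e^{2\pi}-1$, and (H4) holds.

\medskip
\noindent\emph{Proof of Corollary \ref{corphi4}.}
We modify the potential near the vacua, in the spirit of \cite{KK}. Let $\chi$ be a cutoff with values in $[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. With $s=|\phi|-1$, set
\[
W_\delta=W_0+\chi(s/\delta)\Big[\tfrac13\big(1-\cos(\sqrt{12}\,s)\big)-W_0\Big].
\]
Then (H1) holds after rescaling, and $|\partial_\phi^j(W_\delta-W_0)|\lesssim\delta^{3-j}$ for $j\le4$.

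As $\delta\to0$, the potentials $W_\delta''(K_\delta)-4$ converge with a uniform exponential bound. So the Jost functions converge, and (H2) persists. Also $\lambda,Y,Q,Q_0,B$ converge, with $Q,Q_0$ uniformly bounded and $|Y|\lesssim e^{-0.9|x|}$. Here we use that $W_\delta'''(K_\delta)$ is bounded and converges pointwise.

Finally, $W_\delta''''(K_\delta)$ differs from $W_0''''$ by $O(1/\delta)$, and only where $|x|\ge\frac12\log(1/\delta)-C$. This changes $\gamma$ by $O(\delta^{0.8})$. So $A$ and $b$ converge to the values \eqref{phi4}, and (H3), (H4) hold for small $\delta$. \qed

\end{document}
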